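\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\crn}{\operatorname{cr}}
\newcommand{\up}{\lceil n/2\rceil}
\newcommand{\cC}{\mathcal C}

\title{Arrangements of closed curves and the crossing number of $C_m\times C_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Harary, Kainen, and Schwenk conjectured in 1973 that the Cartesian product $C_m\times C_n$ of two cycles has crossing number $(m-2)n$ whenever $3\le m\le n$. This was known for $m\le 7$ and for $n\ge m(m+1)$. We prove the conjecture for all $m$ and $n$.

The proof rests on a theorem about arrangements of closed curves. Suppose that $m$ closed curves each visit $n$ simple closed curves in the same cyclic order, where $n\ge\max\{m,8\}$. If each of the $n$ curves contains fewer than $m$ crossings, then the arrangement has at least $(m-2)n$ crossings. The argument is elementary; the only results it takes from earlier work are the cases $n\le 7$ of the conjecture.
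\end{abstract}

\section{Introduction}\label{sec:intro}

In 1973, Harary, Kainen, and Schwenk \cite{hks} conjectured the following value for the crossing number of the toroidal grid:
\[
\crn(C_m\times C_n)=(m-2)n\qquad\text{for all } 3\le m\le n .
\]
Colour the $n$ copies of $C_m$ in this graph red and the $m$ copies of $C_n$ blue. Draw the blue cycles as concentric circles, and draw each red cycle as a radial path together with one edge returning from the outermost circle to the innermost. Each returning edge crosses $m-2$ circles, so $(m-2)n$ is an upper bound. The problem is to show that no drawing does better.

The conjecture has been verified one value of $m$ at a time: for $m=3$ by Ringeisen and Beineke \cite{rb}; for $m=4$ in \cite{br,dr}; for $m=5$ in \cite{rt,krs}; for $m=6$ in \cite{arr6,rs}; and for $m=7$ in \cite{arr7,ar}. Glebsky and Salazar \cite{gs} proved it for $n\ge m(m+1)$. This leaves, for each $m\ge8$, the range $m\le n<m(m+1)$, which includes the square grids. For that range, Salazar and Ugalde \cite{su} obtained the lower bound $(0.8-\varepsilon)mn$ for large $m$.

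Our starting point is the approach to exact crossing numbers taken by Arroyo, Richter, and Sunohara \cite{ars}. With the Harary--Hill Conjecture in view, they pass from a drawing of $K_n$ to an arrangement of simple closed curves, and they study consistent choices of a side for closed curves in the drawing. The Harary--Hill and Zarankiewicz Conjectures have since been proved by algebraic methods \cite{oa1,oa2}; see \cite{balko,salazar} for expositions of the first proof. The toroidal grid is the classical exact problem in which the closed curves are supplied by the graph itself. We do not need the theorems of \cite{ars}, but we too work with an arrangement and a chosen side of each of its simple closed curves. Our main result is the following.

\begin{theorem}\label{th:main}
If $3\le m\le n$, then $\crn(C_m\times C_n)=(m-2)n$.
\end{theorem}

All curves in this paper are polygonal and lie in the sphere $\mathbb S^2$. A \emph{cyclic $(m,n)$-arrangement} consists of $n$ \emph{red} curves $R_j$, $j\in\mathbb Z_n$, and $m$ \emph{blue} curves, with the following properties.
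\begin{enumerate}[label={\bf(CA\arabic*)},leftmargin=55pt,itemsep=0pt]
\item Each red curve is a simple closed curve. Each blue curve is a closed curve, which may cross itself.
\item Each blue curve $B$ has \emph{marked points} $v(B,j)\in R_j$, $j\in\mathbb Z_n$, which occur along $B$ in this cyclic order. The curve $B$ passes through $v(B,j)$ once, and no curve other than $B$ and $R_j$ contains this point.
\item There are finitely many other points at which two curves meet or a curve meets itself. At each of them, exactly two strands cross transversally.
\end{enumerate}
The points in (CA3) are the \emph{crossings} of the arrangement, and two curves \emph{cross} if they have a crossing in common. A marked point is never counted as a crossing, whether or not $B$ passes from one side of $R_j$ to the other there. The arrangement is \emph{light} if every red curve contains at most $m-1$ crossings.

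\begin{theorem}\label{th:light}
If $n\ge\max\{m,8\}$, then every light cyclic $(m,n)$-arrangement has at least $(m-2)n$ crossings.
\end{theorem}

Theorem \ref{th:main} follows from Theorem \ref{th:light} by the induction that deletes a heavily crossed cycle, which goes back to \cite{rb}. The idea of studying these drawings as systems of closed curves is due to Richter and Thomassen \cite{rt}.

To prove Theorem \ref{th:light}, we try to charge each of the $mn$ pairs $(B,j)$ to its own crossing on a blue curve. When $B$ only touches $R_j$, we follow $B$ back to a recent red curve that does not enclose the point of contact, and forward to a later red curve. Planarity then forces crossings among the resulting blue paths. This part of the proof is a variant of the arguments of Adamsson and Richter \cite{ar} and of Glebsky and Salazar \cite{gs}, including the use of red--red crossings to make up a shortfall.

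The difficulty is that the blue paths have to stay shorter than half of a blue curve; otherwise one crossing may be charged from both of its strands. When $n$ is close to $m$, there need not be any suitably disjoint red curves within that distance. We therefore allow the later red curve to cross the other two, and we collect the uncharged pairs according to the red curve at which their backward paths begin. The red--red crossings that obstruct a good choice of the later curve turn out to be numerous enough to pay for these pairs.

Section \ref{sec:sides} chooses the sides and introduces tangent pairs and their anchors. The charging rules are in Section \ref{sec:charge}, and the uncharged pairs are counted in Section \ref{sec:count}. Section \ref{sec:proof} completes the proofs of both theorems, and Section \ref{sec:conclusion} raises some questions.

\section{Sides, tangent pairs, and anchors}\label{sec:sides}

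In Sections \ref{sec:sides}--\ref{sec:count} we fix a light cyclic $(m,n)$-arrangement with $n\ge\max\{m,8\}$, and we set
\[
h=\lfloor n/2\rfloor,\qquad\text{so that}\qquad h+\up=n .
\]
Indices are integers, with $R_j$ and $v(B,j)$ depending only on $j$ modulo $n$. Each blue curve $B$ is oriented in the direction of increasing index, and $B[i,j]$ is the path along $B$ from $v(B,i)$ to $v(B,j)$. A crossing on $B[s-1,s]$ has \emph{position} $s$ on $B$; positions are also taken modulo $n$. For distinct red curves, we write $x(i,j)=|R_i\cap R_j|$. This number is even.

\begin{lemma}\label{lm:light}
For every $j$:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $R_j$ contains at most $n-1$ crossings and crosses at most $\up-1$ red curves; and
\item all red curves disjoint from $R_j$ lie in one component of $\mathbb S^2\setminus R_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $m\le n$ and two red curves that cross do so at least twice. For (ii), suppose that $R_i$ and $R_{i'}$ lie in different components. Every blue curve $B$ is the union of two paths joining $v(B,i)$ to $v(B,i')$. Both paths meet $R_j$, and only one of them contains $v(B,j)$. Thus all $m$ blue curves cross $R_j$, contrary to lightness.
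\end{proof}

By (i), some red curve is disjoint from $R_j$. Let $D_j$ be the closed disc bounded by $R_j$ that misses all such curves. If $R_i$ and $R_j$ are disjoint, then $D_i$ is connected, misses $R_j$, and has its boundary outside $D_j$. Therefore
\begin{equation}\label{eq:discs}
R_i\cap R_j=\varnothing\quad\Longrightarrow\quad D_i\cap D_j=\varnothing .
\end{equation}
A crossing of $B$ with $R_j$ is \emph{entering} or \emph{leaving}, according as $B$ enters or leaves $D_j$ there.

Let $\beta(j)$ be the largest $i<j$ for which $R_i$ is disjoint from $R_j$. Let $\tau(j)$ be the largest $i$ with $j<i\le j+\up$ for which $R_i$ is disjoint from $R_j$. Lemma \ref{lm:light}(i) shows that both exist and that
\[
j-\up\le\beta(j)<j<\tau(j)\le j+\up .
\]

\begin{definition}
The pair $(B,j)$ is \emph{tangent} if neither $B[\beta(j),j]$ nor $B[j,\tau(j)]$ crosses $R_j$. The \emph{anchor} of a tangent pair $(B,j)$ is the largest $k<j$ such that either $v(B,j)\notin D_k$ or $(B,k)$ is tangent.
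\end{definition}

The points $v(B,\beta(j))$ and $v(B,\tau(j))$ are outside $D_j$. Consequently, if $(B,j)$ is tangent, then the two paths in the definition meet $D_j$ only in $v(B,j)$.

\begin{lemma}\label{lm:anchor}
Let $(B,j)$ be a tangent pair with anchor $k$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item We have $k\ge\beta(j)$. The discs $D_{k+1},\dots,D_j$ all contain $v(B,j)$, and the curves $R_{k+1},\dots,R_j$ pairwise cross.
\item $B$ crosses each $R_i$ with $k<i<j$.
\item For a fixed $B$, the sets of positions $\{k+1,\dots,j\}$ belonging to different tangent pairs $(B,j)$ are disjoint modulo $n$. In particular, different tangent pairs involving $B$ have different anchors.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $v(B,j)\notin D_{\beta(j)}$, we have $k\ge\beta(j)$. For $k<i<j$, the maximality of $k$ shows that $v(B,j)\in D_i$ and that $(B,i)$ is not tangent. With \eqref{eq:discs}, this gives (i) and (ii). It also shows that $k$ is at least the index of the preceding tangent pair on $B$, which gives (iii).
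\end{proof}

The \emph{class} $\cC(k,j)$ is the set of blue curves $B$ for which $(B,j)$ is tangent with anchor $k$. We need two more terms.

\begin{definition}
An index $\ell>k$ is \emph{full} for $k$ if $R_\ell$ crosses every $R_i$ with $k<i<\ell$; equivalently, $\beta(\ell)\le k$. A \emph{target} for $\cC(k,j)$ is an index $\ell$ satisfying
\[
j<\ell\le\min\{\tau(j),\,k+h\}.
\]
A target is \emph{full} if it is full for $k$.
\end{definition}

\section{Charging pairs to crossings}\label{sec:charge}

Suppose that each class has been assigned either one of its targets or no target. The assignment will be chosen in Section \ref{sec:count}; everything in this section holds for every assignment. We charge pairs to crossings by four rules. The first deals with all the pairs that are not tangent.

\begin{enumerate}[label={\bf(R\arabic*)},leftmargin=45pt]
\item Suppose $(B,j)$ is not tangent. If $B[j,\tau(j)]$ crosses $R_j$, charge $(B,j)$ to the last such crossing. Otherwise, charge it to the first crossing of $B[\beta(j),j]$ with $R_j$.
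\end{enumerate}

The members of a class with no target remain uncharged. Now let $\cC(k,j)$ have target $\ell$, and let $B\in\cC(k,j)$.

\begin{enumerate}[label={\bf(R\arabic*)},leftmargin=45pt,start=2]
\item If $B[k,\ell]$ has an entering crossing with $R_k$, charge $(B,j)$ to one such crossing.
\item If (R2) does not apply, $\ell$ is not full, and $B[k,j]$ crosses $R_\ell$, charge $(B,j)$ to the last crossing of $B[k,j]$ with $R_\ell$.
\end{enumerate}

Call $B$ \emph{clean} if (R2) does not apply and $B[k,j]$ does not cross $R_\ell$. For a clean $B$, put $p_B=v(B,j)$. Let $P_B$ be the part of $B[k,j]$ from its last point on $R_k$ to $p_B$, and let $Q_B$ be the part of $B[j,\ell]$ from $p_B$ to its first point on $R_\ell$.

\begin{enumerate}[label={\bf(R\arabic*)},leftmargin=45pt,start=4]
\item As long as the class has uncharged clean members $B$ and $B'$, possibly equal, such that $P_B$ crosses $Q_{B'}$, charge $(B,j)$ to one such crossing.
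\end{enumerate}

\begin{lemma}\label{lm:injective}
No crossing is charged more than once, and no crossing between two red curves is charged.
\end{lemma}

\begin{proof}
Rule (R4) uses blue--blue crossings and the other rules use red--blue crossings.

Consider a crossing charged by $(B,j)$ under (R4). It has a position $s$ on $B$ and a position $s'$ on $B'$, with $k<s\le j<s'\le\ell$. Hence $0<s'-s\le h-1<n/2$. The crossing therefore determines which of its two strands is the one in position $s$. That strand determines $B$ and $s$, and these determine $j$ by Lemma \ref{lm:anchor}(iii).

Now fix $B$ and $i$. A charged crossing of $B$ with $R_i$ is of one of the following kinds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item It comes from the first alternative in (R1). It is leaving, and its position is in $(i,\,i+\up]$.
\item It comes from the second alternative in (R1). It is entering, and its position is in $(\beta(i),\,i]\subseteq(i-\up,\,i]$.
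\item It comes from (R2), with $k=i$. It is entering, and its position is in $(i,\,i+h]$.
\item It comes from (R3), with $\ell=i$. Its position is in $(i-h,\,i)$.
\end{enumerate}
There is at most one charge of kind (a) or (b). By Lemma \ref{lm:anchor}(iii), there is at most one of kind (c), and different charges of kind (d) have different positions. Since $h+\up=n$, positions distinguish (a) from (d), (b) from (c), and (c) from (d). Directions distinguish (a) from (c).

It remains to compare (b) with a charge of kind (d) made by $B\in\cC(k,j)$. The target $i$ is not full, so $\beta(i)>k$. If $\beta(i)\ge j$, then the position of this charge is in $(k,j]$, which is disjoint from $(\beta(i),i]$. If $k<\beta(i)<j$, then $v(B,j)\in D_{\beta(i)}$ by Lemma \ref{lm:anchor}(i), so $v(B,j)\notin D_i$ by \eqref{eq:discs}. The last crossing of $B[k,j]$ with $R_i$ is then leaving, and so it is not of kind (b).
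\end{proof}

The next lemma is an application of Euler's formula. When $R_k$, $R_j$, and $R_\ell$ are pairwise disjoint, it amounts to the non-planarity of $K_{3,3}$.

\begin{lemma}\label{lm:euler}
Let $\cC(k,j)$ have target $\ell$, and put $a=x(k,j)$, $c=x(k,\ell)$, and $d=x(j,\ell)$. Let $t$ be the number of its clean members that remain uncharged. Then
\begin{equation}\label{eq:euler}
t\le\max\{2,\,a+2d\}+\max\{0,\,c-2\}.
\end{equation}
Moreover:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item if $c+d\le2$, then $t\le\max\{2,a\}$; and
\item if $a=0$ and $(c,d)$ is either $(0,4)$ or $(2,2)$, then $t\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $t>0$. In this proof, $B$ ranges over the $t$ uncharged clean members.

First, $p_B\notin D_k$. This is immediate from the definition of the anchor unless $(B,k)$ is tangent. In that case $B$ departs from $v(B,k)$ outside $D_k$, and it does not enter $D_k$ before $p_B$, because (R2) does not apply. Again because (R2) does not apply, $Q_B$ misses $D_k$. Cleanliness shows that $P_B$ misses $R_\ell$. Since $\beta(j)\le k$ and $\ell\le\tau(j)$, both $P_B$ and $Q_B$ meet $D_j$ only in $p_B$. Finally, since (R4) has terminated, the sets $P_B\setminus\{p_B\}$ are disjoint from the sets $Q_{B'}\setminus\{p_{B'}\}$.

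It follows that the sets in the following list are pairwise disjoint and path-connected, and that they contain none of the points $p_B$:
\begin{itemize}[itemsep=0pt]
\item the set $D_k\cup\bigcup_B(P_B\setminus\{p_B\})$;
\item the components of $(R_\ell\setminus D_k)\cup\bigcup_B(Q_B\setminus\{p_B\})$, say $L$ in number; and
\item those components of $\operatorname{int}(D_j)\setminus(D_k\cup R_\ell)$ that have some $p_B$ on their boundary, say $J$ in number.
\end{itemize}
Each $p_B$ is the end of three arcs that otherwise lie in sets from this list, one of each of the three kinds. In each set, choose a tree containing the arcs that run into it, and contract the tree, apart from its ends $p_B$, to a vertex. We obtain a simple planar bipartite graph with $t+1+L+J$ vertices and $3t$ edges. Thus $3t\le 2(t+1+L+J)-4$, that is,
\[
t\le 2J+2L-2 .
\]

Every $Q_B$ ends in $R_\ell\setminus D_k$, so $L\le\max\{1,c/2\}$. Each component of $R_j\setminus(D_k\cup R_\ell)$ borders a single component of $\operatorname{int}(D_j)\setminus(D_k\cup R_\ell)$. The set $R_j\setminus D_k$ is all of $R_j$ if $a=0$, and otherwise it consists of $a/2$ arcs. Removing at most $d$ further points, we find that $J\le\max\{1,\,a/2+d\}$. This proves \eqref{eq:euler}, from which (i) and (ii) follow except when $c=0$ and $d>0$.

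Suppose, then, that $c=0$. The discs $D_k$ and $D_\ell$ are disjoint, and $P_B$ joins $p_B$ to $R_k$ without meeting $R_\ell$. Hence every $p_B$ lies in $R_j\setminus(D_k\cup D_\ell)$, and also $L=1$. If $a=0$, then $R_j\setminus(D_k\cup D_\ell)$ has $d/2$ components, so $t\le d$; this is what is required for $d=2$ and for $d=4$. If $a>0$ and $d=2$, then it has $a/2+1$ components. Two of them abut the arc $R_j\cap D_\ell$. They are joined by a path through $\operatorname{int}(D_j)$ that runs alongside $R_\ell\cap D_j$, just outside $D_\ell$, and so avoids $D_k$. Therefore $J\le a/2$ and $t\le a$.
\end{proof}

If the target is not full, then every uncharged member of the class is clean, so Lemma \ref{lm:euler} bounds the number of all its uncharged members. If the target $\ell$ is full, there may be further uncharged members, but each of these crosses $R_\ell$.

\section{The pairs left uncharged}\label{sec:count}

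The red--red crossings are still unused, and we can afford to leave a further $2n$ pairs uncharged. We divide this allowance among the anchors. For $k<\ell\le k+h$, define the \emph{share}
\[
u(k,\ell)=
\begin{cases}
x(k,\ell)&\text{if }\ell-k<n/2\\
x(k,\ell)/2&\text{if }\ell-k=n/2
\end{cases}
\quad+\quad
\begin{cases}
2&\text{if }\beta(\ell)=k\\
0&\text{otherwise,}
\end{cases}
\]
and let $S_k=\sum_{\ell=k+1}^{k+h}u(k,\ell)$. Each pair of red curves is counted with total weight one in the first terms, and each $\ell$ has just one $\beta(\ell)$. Thus, if $X$ is the number of red--red crossings, then
\begin{equation}\label{eq:shares}
\sum_{k\in\mathbb Z_n}S_k\le X+2n .
\end{equation}

\begin{proposition}\label{pr:anchor}
For every $k$, targets may be assigned to the classes $\cC(k,j)$ so that at most $S_k$ tangent pairs with anchor $k$ remain uncharged.
\end{proposition}

\begin{proof}
We may take $k=0$. Write $\cC_j=\cC(0,j)$, $c_\ell=x(0,\ell)$, $u_\ell=u(0,\ell)$, and $S=S_0$. Let $U$ denote the number of uncharged tangent pairs with anchor $0$. We start with three observations.

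\begin{enumerate}[label={\bf(O\arabic*)},leftmargin=45pt]
\item The classes $\cC_j$ are pairwise disjoint, so $U\le m\le n$. If $\cC_j\neq\varnothing$, then $1,\dots,j$ are all full, and every member of $\cC_j$ crosses each of $R_1,\dots,R_{j-1}$. This is Lemma \ref{lm:anchor}.

\item If $\ell\le h$ is full, then $u_\ell=\max\{2,c_\ell\}$. Indeed, $\beta(\ell)=0$ precisely when $c_\ell=0$; and if $\ell=n/2$, then $R_\ell$ already crosses $n/2-1$ red curves, which forces $c_\ell=0$. If $\ell$ is not full, then $u_\ell$ is $c_\ell$ for $\ell<n/2$ and is $c_\ell/2$ for $\ell=n/2$.

\item $\cC_j$ is empty for $j>h$, and $|\cC_{n/2}|\le u_{n/2}$ if $n$ is even. To see this, suppose $j\ge2$ and $\cC_j\ne\varnothing$. Then $j\le\up$ by Lemma \ref{lm:anchor}(i), and counting the crossings on $R_1$ gives $2(j-1)+|\cC_j|\le n-1$. Hence $j\le n/2$, and $|\cC_j|\le 1$ if $j=n/2$.
\end{enumerate}

For $j\le h$, call $\cC_j$ \emph{easy} if either $|\cC_j|\le u_j$ or it has a target $\ell$ that is not full and satisfies $c_\ell+x(j,\ell)\le2$. By Lemma \ref{lm:euler}(i) and (O2), an easy class can be left with at most $u_j$ uncharged members. If all the classes are easy, we are done.

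Otherwise, let $j$ be least such that $\cC_j$ is not easy. By (O3), $j<n/2$. We treat the classes $\cC_i$ with $i<j$ as just described, and we assign no target to those with $i>j$. Put
\[
a=c_j,\qquad d_\ell=x(j,\ell),\qquad N=n-1-\sum_{\substack{i\in\mathbb Z_n\\ i\ne j}}x(j,i).
\]
At most $N$ blue curves cross $R_j$, so (O1) gives
\begin{equation}\label{eq:later}
\sum_{i>j}|\cC_i|\le N .
\end{equation}
Since $\cC_j$ is not easy,
\begin{equation}\label{eq:four}
c_\ell+d_\ell\ge4\quad\text{for every target $\ell$ of $\cC_j$ that is not full.}
\end{equation}
There are $\up-2$ indices $i\ne j$ with $0<i<n/2$. For those with $i<j$, the curve $R_i$ crosses $R_j$.

\medskip\noindent{\bf Case 1.} \emph{For some $\ell$ with $j<\ell<n/2$, the curve $R_\ell$ is disjoint from $R_j$.}

Let $g\ge1$ be the number of such indices. Each of them is a target that is not full, so its share is at least $4$ by \eqref{eq:four}. Assign one of them, say $\ell$, to $\cC_j$. By \eqref{eq:euler}, at most $u_j+c_\ell-2$ members of $\cC_j$ remain uncharged. Since $u_\ell=c_\ell$, we are done if all the later classes are empty.

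Otherwise some index $i$ with $j<i\le h$ is full, and it has share at least $2$. Using \eqref{eq:later}, we get
\begin{equation}\label{eq:case1}
U\le\sum_{i\le j}u_i+c_\ell-2+N,\qquad
S\ge\sum_{i\le j}u_i+c_\ell+4(g-1)+2 .
\end{equation}
Thus $U\le S$ if $N\le4g$. The curve $R_j$ crosses at least $\up-2-g$ red curves, so $N\le2g+2$ if $n$ is odd and $N\le2g+3$ if $n$ is even. As $2g+2\le4g$, only $N=2g+3$ remains. In that event $n$ is even and $R_{n/2}$ is disjoint from $R_j$. Then $n/2$ is a target that is not full, so $u_{n/2}\ge2$ by \eqref{eq:four}. This share was not counted in \eqref{eq:case1}, and again $U\le S$.

\medskip\noindent{\bf Case 2.} \emph{$R_j$ crosses every $R_i$ with $0<i<n/2$ and $i\ne j$.}

Now $\tau(j)\ge n/2$, so every $\ell$ with $j<\ell\le h$ is a target of $\cC_j$. Two crossings with each of these $\up-2$ curves account for $n-4$ crossings on $R_j$ if $n$ is even, and for $n-3$ if $n$ is odd. The number of red--red crossings on $R_j$ is even and at most $n-1$. Hence $R_j$ has at most two \emph{additional} red--red crossings.

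Call an index $\ell\in\{1,\dots,h\}$ \emph{poor} if $u_\ell<2$. A poor index is not full, so it exceeds $j$ and satisfies \eqref{eq:four}. If $\ell<n/2$, then $c_\ell=0$, and therefore $d_\ell=4$. If $\ell=n/2$, then $c_\ell\le2$, and therefore $c_\ell=d_\ell=2$. In either event, both additional crossings are with $R_\ell$.

\medskip\noindent{\bf Case 2a.} \emph{There is a poor index $\ell$.}

This index is then the only poor one, $a=0$, and $N\le1$. Assign $\ell$ to $\cC_j$. By Lemma \ref{lm:euler}(ii), at most four members of $\cC_j$ remain uncharged. The index $1$ is full, so it is not poor, and $h\ge4$. Thus $u_1\ge2$ and
\[
S-u_1\ge2(h-2)\ge\max\{4,\,n-5\}.
\]
If $j=1$, then $U\le4+N\le5<S$.

Suppose $j>1$. At most $u_1$ members of $\cC_1$ are uncharged, and every member of every other class crosses $R_1$. If at least three of $1,\dots,h$ are full, then $R_1$ crosses at least two red curves, and hence at most $n-5$ blue curves. This gives $U\le u_1+n-5\le S$. If only two are full, then $j=2$ and all the later classes are empty, so $U\le u_1+4\le S$.

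\medskip\noindent{\bf Case 2b.} \emph{There is no poor index.}

Here $S\ge u_1+2(h-1)\ge2h$. If $n$ is even, then $U\le n\le S$ by (O1). So let $n=2h+1$, with $h\ge4$. If $j>1$, then $R_1$ crosses $R_j$, and hence at most $n-3$ blue curves. As in Case 2a, $U\le u_1+n-3\le S$.

We are left with $j=1$. For every $\ell$ with $1<\ell\le h$, the curve $R_1$ crosses $R_\ell$ and also the other $h-2$ curves among $R_2,\dots,R_h$. Since $n-1-2(h-2)=4$, we have
\begin{equation}\label{eq:budget}
d_\ell\ge2\qquad\text{and}\qquad a+d_\ell+N\le4 .
\end{equation}
If some such $\ell$ is not full, then $c_\ell=u_\ell\ge2$, and we assign $\ell$ to $\cC_1$. By \eqref{eq:euler}, \eqref{eq:later}, and \eqref{eq:budget},
\[
U\le(a+2d_\ell+c_\ell-2)+N\le c_\ell+d_\ell+2\le c_\ell+6\le c_\ell+2(h-1)\le S .
\]
If all of them are full, then $R_1,\dots,R_h$ pairwise cross, and we assign the target $2$ to $\cC_1$. Let $N'$ be the number of blue curves that cross $R_2$. Counting the crossings on $R_2$ gives $c_2+d_2+N'\le4$; in particular, $c_2\le2$. At most $N'$ uncharged members of $\cC_1$ fail to be clean. Consequently,
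\[
U\le N'+(a+2d_2)+N=(N'+d_2)+(a+d_2+N)\le8\le S .
\]
This completes the last case.
\end{proof}

\section{Proofs of Theorems \ref{th:light} and \ref{th:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:light}]
For each $k\in\mathbb Z_n$, assign targets to the classes with anchor $k$ as in Proposition \ref{pr:anchor}. These choices do not interfere with one another, since Rules (R2)--(R4) are applied within each class separately.

Rule (R1) charges every pair that is not tangent. By \eqref{eq:shares}, at most $X+2n$ tangent pairs remain uncharged. Lemma \ref{lm:injective} now shows that there are at least $mn-X-2n$ crossings that involve a blue curve. Adding the $X$ red--red crossings gives at least $(m-2)n$ in all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The upper bound was given in the introduction. For the lower bound we use induction on $m+n$. The equality $\crn(C_m\times C_n)=(m-2)n$ for $3\le m\le n\le7$ is contained in the results of \cite{rb,br,dr,rt,krs,arr6,rs,arr7,ar}, so we may assume $n\ge8$.

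Take a crossing-minimal drawing of $C_m\times C_n$. As usual, we may assume that its edges are polygonal, that edges meet only at common ends or at transversal crossings, and that no three edges pass through one crossing.

Suppose first that at least $m$ crossings involve edges of one red cycle. Deleting the edges of that cycle removes these crossings and leaves a drawing of a subdivision of $C_m\times C_{n-1}$. If $n>m$, then induction shows that the original drawing has at least
\[
(m-2)(n-1)+m>(m-2)n
\]
crossings. If $n=m$, then $C_m\times C_{n-1}$ is isomorphic to $C_{m-1}\times C_m$, and induction gives at least $(m-3)m+m=(m-2)m$ crossings.

We may therefore assume that each red cycle is involved in at most $m-1$ crossings. At a self-crossing of a closed curve there are two ways to reconnect the four strands without a crossing, and one of them leaves a single closed curve. Use it, in a small neighbourhood of the crossing, to remove each self-crossing of each red cycle in turn. The red cycles become simple closed curves through the same vertices, and all other crossings are unaffected. The order of the vertices along a red curve may change, but (CA1)--(CA3) place no condition on that order.

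With the vertices as marked points, we now have a light cyclic $(m,n)$-arrangement with no more crossings than the drawing. By Theorem \ref{th:light}, it has at least $(m-2)n$ crossings.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorem \ref{th:light} uses the order of the marked points along the blue curves only. The order along the red curves is needed just for the induction in Theorem \ref{th:main}, which exchanges the two colours when it passes from $C_m\times C_m$ to $C_{m-1}\times C_m$. The curve systems of Richter and Thomassen \cite{rt} carry no order at all, and our argument does not apply to them.

\begin{enumerate}[label={\bf Question \arabic*.},leftmargin=80pt]
\item Does Theorem \ref{th:light} remain true if the blue curves may visit the red curves in different cyclic orders?

\item What are the crossing-minimal drawings of $C_m\times C_n$? In a light one, the proof shows that every crossing involving a blue curve is charged and that equality holds in Proposition \ref{pr:anchor} for every anchor. These conditions may be strong enough to yield a classification.

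\item The recent proof of the Harary--Hill Conjecture extends to the odd crossing number of drawings in which adjacent edges do not cross \cite{balko}. Is the same true of Theorem \ref{th:main}? Our proof depends on distinguishing individual crossings between the same two curves, so a different argument seems to be required.
\end{enumerate}

\end{document}
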